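\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\bn}{\mathbf n}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Unbalanced convolutions have exponent of distribution $6/11$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convolve an arbitrary divisor-bounded sequence with a Siegel--Walfisz sequence of length between $\exp((\log x)^{\varepsilon})$ and $x^{\varepsilon}$. We prove that the result is equidistributed in a fixed residue class $a$ on average over the moduli up to $x^{6/11-\varepsilon}$, with a saving of any power of $\log x$. Fouvry and Radziwi\l\l{} obtained the exponent $17/33$, and the best previous exponent, due to Pascadi, was $207/389$. Uniformly in $1\le|a|\le x/12$ we obtain $377/704$, which still exceeds $207/389$, and we obtain $101/192$ for all lengths of the short sequence up to $x^{25/256-\varepsilon}$. The proof uses no bound for forms in Kloosterman fractions. After amplification we count integer matrices of determinant $a$, by writing the count as a correlation of two horocycles.
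\end{abstract}

\maketitle

\section{Introduction}

The large sieve shows that a multiplicative convolution of length $x$ is well distributed in arithmetic progressions for most moduli below $x^{1/2}$. Going further is the task of \emph{dispersion estimates}. Given sequences $\boldsymbol\alpha=(\alpha_m)_{m\sim M}$ and $\boldsymbol\beta=(\beta_n)_{n\sim N}$, where $m\sim M$ means $M<m\le 2M$, one asks for which $Q>x^{1/2}$ the bound
\begin{equation}\label{goal}
\sum_{\substack{q\sim Q\\(q,a)=1}}\Big|\sum_{\substack{x<mn\le 2x\\ mn\equiv a\md q}}\alpha_m\beta_n-\frac1{\varphi(q)}\sum_{\substack{x<mn\le 2x\\ (mn,q)=1}}\alpha_m\beta_n\Big|\ll_A \frac{x}{(\log x)^{A}}
\end{equation}
holds for every $A>0$. Some hypothesis on small moduli is needed, and we make the usual one.

\begin{definition}
The sequence $(\beta_n)_{n\sim N}$ is \emph{Siegel--Walfisz} if, for some $k$ and every $A>0$,
\[
\sum_{\substack{n\le y,\ (n,r)=1\\ n\equiv b\md q}}\beta_n-\frac1{\varphi(q)}\sum_{\substack{n\le y\\(n,qr)=1}}\beta_n\ll_A\tau_k(r)N(\log N)^{-A}
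\]
uniformly in $y,q,r\ge1$ and $(b,q)=1$. Here $\tau_k$ is the $k$-fold divisor function.
\end{definition}

The dispersion estimates of Fouvry \cite{Fo84,Fo87} and of Bombieri, Friedlander and Iwaniec \cite{BFI} require $N>Q^2/x$, so they gain no power of $x$ when $N=x^{o(1)}$. Following work of Green \cite{Green}, Fouvry and Radziwi\l\l{} \cite{FR} removed this restriction. For $N\ge\exp((\log x)^\varepsilon)$ and $1\le |a|\le x/12$ they proved \eqref{goal} in the range $Q\le x^{17/33-\varepsilon}N^{-12/11}$. They deduced the range $Q\le x^{53/105-\varepsilon}$ for all such $N\le x^{7/90-\varepsilon}$.

There have been three improvements since. Wright \cite{Wr} replaced $12/11$ by $28/33$, and $53/105$ by $45/89$. Dong, Robles and Zeindler \cite{DRZ} obtained the range $|a|^6Q^{27}N^{35}\le x^{14-\varepsilon}$. Pascadi \cite[Corollary 1.4]{Pa} obtained
\begin{equation}\label{pascadi}
Q\le x^{207/389-\varepsilon}N^{-468/389},\qquad 1\le|a|\le x^{175/389}.
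\end{equation}

Our first result enlarges these ranges in each of $Q$, $N$ and $a$.

\begin{corollary}\label{cor:main}
Let $k\ge1$ and $\varepsilon>0$. Suppose that $|\alpha_m|\le\tau_k(m)$, that $|\beta_n|\le\tau_k(n)$, and that $\boldsymbol\beta$ is Siegel--Walfisz. Then \eqref{goal} holds for every $A>0$, uniformly for
\[
MN/2\le x\le 4MN,\qquad N\ge\exp((\log x)^\varepsilon),\qquad 1\le|a|\le x/12,
\]
under any one of the following conditions:
\begin{enumerate}
\item $N\le x^{25/256-\varepsilon}$ and $Q^{11}N^2\big(|a|^{7/64}+N^{14/25}\big)\le x^{6-\varepsilon}$;
\item $N\le x^{25/256-\varepsilon}$ and $Q\le x^{101/192-\varepsilon}$;
\item $N\le x^{25/214-\varepsilon}$, $Q\le x^{214/403-\varepsilon}$ and $|a|\le x^{1/4}$.
\end{enumerate}
\end{corollary}

For fixed $a$, part (i) allows $Q\le x^{6/11-\varepsilon}N^{-64/275}$. In the whole range $|a|\le x/12$ it allows $Q\le x^{377/704-\varepsilon}N^{-2/11}$, which already goes beyond \eqref{pascadi}. The numerical values are
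\[
\frac{17}{33}=0.5151\ldots,\quad \frac{207}{389}=0.5321\ldots,\quad \frac{377}{704}=0.5355\ldots,\quad \frac6{11}=0.5454\ldots
\]
In parts (ii) and (iii) the level does not decrease as $N$ grows. Their exponents $0.5260\ldots$ and $0.5310\ldots$ should be compared with $45/89=0.5056\ldots$

\subsection{Precise statement of the main theorem}

Put $X=MN$ and $\LL=\log 2X$. For a set $\mathcal Q$ of integers $q\sim Q$ coprime to $a$, let
\[
\Delta(\boldsymbol\alpha,\boldsymbol\beta,\mathcal Q,a)=\sum_{q\in\mathcal Q}\Big|\sum_{mn\equiv a\md q}\alpha_m\beta_n-\frac1{\varphi(q)}\sum_{(mn,q)=1}\alpha_m\beta_n\Big|.
\]
The influence of small conductors is measured by
\[
\mathcal E(\boldsymbol\beta,\mathcal Q)=\sum_{\substack{fv\in\mathcal Q\\ f>1}}\frac1{\varphi(f)^2\varphi(v)}\ \sideset{}{^*}\sum_{\chi\bmod f}|B_v(\chi)|^2,\qquad B_v(\chi)=\sum_{(n,v)=1}\beta_n\chi(n),
\]
where the star restricts the sum to primitive characters.

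\begin{theorem}\label{thm:main}
Let $k\ge1$ and $0<\varepsilon<1$. There are $\eta=\eta(\varepsilon)>0$ and $\kappa=\kappa(k)$ with the following property. Let $M,N,Q\ge1$ and $1\le|a|\le X/3$, and suppose that either
\begin{equation}\label{condA}
N^2\big(N+Q^2/X\big)^6\big(|a|^{7/64}+N^{14/25}\big)\le QX^{-\varepsilon}
\end{equation}
or
\begin{equation}\label{condB}
N\ge Q^2X^{-1+\varepsilon}\quad\text{and}\quad N^4\big(|a|^{7/64}+N^{7/25}\big)\le QX^{-\varepsilon}.
\end{equation}
Then for every $\boldsymbol\alpha$, every $\boldsymbol\beta$ with $|\beta_n|\le\tau_k(n)$, and every $\mathcal Q$ as above,
\[
\Delta(\boldsymbol\alpha,\boldsymbol\beta,\mathcal Q,a)\ll_{k,\varepsilon}\LL^{\kappa}\,\|\boldsymbol\alpha\|_2\,\big(M\mathcal E(\boldsymbol\beta,\mathcal Q)+MN+MN^2X^{-\eta}\big)^{1/2}.
\]
\end{theorem}

For prime moduli no Siegel--Walfisz hypothesis is needed. The next statement extends \cite[Theorem 1.2]{FR}.

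\begin{theorem}\label{thm:prime}
In Theorem \ref{thm:main}, suppose in addition that $|\alpha_m|\le\tau_k(m)$ and that $\mathcal Q$ consists of primes. Then
\[
\Delta(\boldsymbol\alpha,\boldsymbol\beta,\mathcal Q,a)\ll_{k,\varepsilon}X\LL^{O_k(1)}\big(N^{-1/2}+X^{-\eta/2}\big).
\]
\end{theorem}

We describe the proof when $a=1$ and $N=X^{o(1)}$. Put $H=Q^2/X$. The dispersion method leads to a graph on the moduli, in which two moduli are joined when a certain pair of congruences has a solution $m\asymp M$. This graph has density about $1/H$. The papers \cite{FR,Wr,DRZ,Pa} expand its adjacency matrix into $H$ additive characters. They must then save a factor $H$ in a trilinear form in Kloosterman fractions, of the kind studied by Bettin and Chandee \cite{BC}. We do not expand, and so any power saving over the trivial bound is enough.

We use the amplifier of Duke, Friedlander and Iwaniec \cite{DFI}, of length $L$ slightly larger than $H$. It replaces edges by paths $q_1,q_0,q_2$ with $\ell_1q_1-\ell_2q_2=dq_0$, where $\ell_1,\ell_2,d\ll L$. These paths are numerous enough to cover all pairs $(q_1,q_2)$. As in \cite{Pa}, the next application of the Cauchy--Schwarz inequality keeps everything except $q_1,q_2$ inside the square. It leaves $L^6$ problems of counting matrices in $\mathrm{SL}_2(\Z)$ of size $Q$, each with congruence conditions of level $L^6$.

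Each count is a correlation of two horocycles of length slightly less than $Q$. After a third application of the Cauchy--Schwarz inequality we only need upper bounds for the self-intersections of each horocycle, summed over all the levels. The main point is that, for \emph{both} horocycles, a generic self-intersection determines $\ell_1,\ell_2,d$ up to a divisor function. The diagonal terms are acceptable when $L^6<Q$, that is, when $Q<X^{6/11}$.

The use of upper bounds for lattice points to control the exceptional spectrum is in the spirit of Sarnak and Xue \cite{SX}, and averaging over the level for this purpose goes back to Deshouillers and Iwaniec \cite{DI}. Our Lemma \ref{lem:count} follows the approach of Grimmelt and Merikoski \cite{GM} to automorphic kernels. Pascadi \cite{Pa} absorbs the level by a divisor bound on one side of the Kuznetsov formula. He also remarks that a large sieve on the other side might improve his estimates, without pursuing this.

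One expects \eqref{goal} to hold for fixed $a$ and all $Q\le x^{1-\varepsilon}$. We do not prove this. The exponent $6/11$ comes from the diagonal terms just mentioned, and Selberg's eigenvalue conjecture would not raise it in our argument.

\section{Conventions and lemmas}

\subsection{Conventions}
We assume that $X$ is large. A factor $X^{o(1)}$ in an upper bound stands for $O_\epsilon(X^\epsilon)$ for every $\epsilon>0$. We put $\vartheta=7/64$ and $e(y)=e^{2\pi iy}$, and fix a smooth function $\psi$ with $\one_{[1,2]}\le\psi\le\one_{[1/2,5/2]}$.

Let $G=\mathrm{SL}_2(\R)$ and $\Gamma=\mathrm{SL}_2(\Z)$, and let $U$ be the group generated by $\mathsf u=\smat1101$. For $a\ge1$, let $\mathcal M_a$ be the set of integer matrices of determinant $a$. For a real matrix $g$ of determinant $a$, and for $\gamma\in\Gamma$, we write
\[
g=\begin{pmatrix}u_1&u_2\\p_1&p_2\end{pmatrix},\qquad\theta_i=\frac{u_i}{p_i},\qquad\rho=\frac{p_2}{p_1},\qquad \gamma=\begin{pmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{pmatrix}.
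\]
Matrices act on column vectors, which we print as rows.

Fix a large absolute constant $C_0$. For $K>0$ put
\[
\mathcal S(K)=\{z\in\mathbb C:\ |\Re z|\le C_0,\ C_0^{-1}\le K\Im z\le C_0\}.
\]
Let $\mu_K$ be the product of counting measure and hyperbolic area on the set of pairs $(\gamma,z)\in\Gamma\times\mathcal S(K)$ with $\gamma z\in\mathcal S(K)$.

\subsection{Lemmas}
Let $a,\mathfrak q\ge1$ be coprime, and let $\Omega$ be a finite set on which $\mathrm{GL}_2(\Z/\mathfrak q\Z)$ acts. Consider the space $L^2(\Gamma\backslash(G\times\Omega))$, formed with Haar measure on $G$ and counting measure on $\Omega$. It carries the commuting operators
\[
\pi(b)F(h,\omega)=F(hb,\omega)\quad(b\in G),\qquad \mathsf T_aF(h,\omega)=\sum_{g\in\Gamma\backslash\mathcal M_a}F(gh/\sqrt a,g\omega).
\]
Let $\Pi$ be the orthogonal projection onto the $G$-invariant functions. Put $\|F\|_*=\|F\|+\|\partial F\|$, where $\partial$ is differentiation along $\mathrm{SO}(2)$. The following standard estimate is our only input from the theory of automorphic forms.

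\begin{lemma}\label{lem:mixing}
Let $T\ge1$ and $b=\smat{0}{T^{-1/2}}{-T^{1/2}}{0}$. For smooth compactly supported $F_1,F_2$ we have, uniformly in $\mathfrak q$ and $\Omega$,
\[
\langle \mathsf T_a\pi(b)F_1,F_2\rangle=\langle \mathsf T_a\Pi F_1,F_2\rangle+O_\epsilon\big(T^{-1}(aT)^{1/2+\vartheta+\epsilon}\|F_1\|_*\|F_2\|_*\big).
\]
\end{lemma}

\begin{proof}
Our space embeds in a finite sum of copies of $L^2(\Gamma\backslash(G\times\mathrm{GL}_2(\Z/\mathfrak q\Z)))$. This is the automorphic $L^2$-space for $\mathrm{GL}_2$ of principal level $\mathfrak q$, and $\mathsf T_a$ is the usual Hecke operator on it. The kernel of $\Pi$ consists of the cuspidal and the continuous spectrum. By the bounds of Kim and Sarnak \cite{KS}, on this kernel $\mathsf T_a$ has norm at most $\tau_2(a)a^{1/2+\vartheta}$, and no complementary series with Laplace eigenvalue below $1/4-\vartheta^2$ occurs. The second fact gives
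\[
\langle\pi(b)F,F'\rangle\ll_\epsilon T^{-1/2+\vartheta+\epsilon}\|F\|\,\|F'\|
\]
for $\mathrm{SO}(2)$-eigenvectors $F,F'$ in the kernel; see \cite[Theorem 2.1]{Sha} or \cite[\S9.1]{Ve}. Finally, the norms of the $\mathrm{SO}(2)$-components of any $F$ have sum $O(\|F\|_*)$.
\end{proof}

We now turn this into a counting statement. We write $\mathbb E_{\bar g}$ for the average over the matrices $\bar g$ modulo $\mathfrak q$ of determinant $a$.

\begin{lemma}\label{lem:count}
Let $K_1>0$ and $K_2,T\ge1$, and put $Q_*=(aTK_1K_2)^{1/2}$. Let $f(\theta,\omega;\bw)$ be a smooth function on $\R\times\Omega\times\R^4$, supported in $\bw\in[-10,10]^4$, with $f(\theta+1,\mathsf u\omega;\bw)=f(\theta,\omega;\bw)$. Suppose that
\[
|\partial_\theta^{i}\partial_{\bw}^{\mathbf j}f(\theta',\omega;\bw)|\le K_1^{i}A(\theta,\omega)\qquad\text{for } i+|\mathbf j|\le20,\quad|\theta'-\theta|\le C_0/K_1.
\]
Let $\lambda,\lambda'$ be real affine functions whose slopes are at most $2K_2$ in absolute value. Put
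\[
F(g,\omega)=f\big(\theta_1,\omega;\log(p_1/Q_*),\rho,\lambda(\rho),\lambda'(\rho)\big)
\]
if $p_1>0$, and $F(g,\omega)=0$ otherwise. Then for every $\omega_0\in\Omega$,
\[
\sum_{g\in U\backslash\mathcal M_a}F(g,g\omega_0)=c_a\int_{\R^2}\int_0^1\mathbb E_{\bar g}F(g,\bar g\omega_0)\,d\theta_1\,dp_1\,dp_2+O_\epsilon\big((aT)^{1/2+\vartheta+\epsilon}\sqrt{I_1I_2}\big).
\]
Here $c_a\ll\tau_2(a)$ depends only on $a$, and
\[
I_1=\int\sum_{\omega\in\Omega}A(\Re z,\omega)A(\Re\gamma z,\gamma\omega)\,d\mu_{K_1},\qquad I_2=\int\one_{\gamma\omega_0=\omega_0}\,d\mu_{K_2}.
\]
\end{lemma}

\begin{proof}
On an open subset of $G$ we have the coordinates
\[
h=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}\begin{pmatrix}1&0\\v&1\end{pmatrix},\qquad dh=\frac{d\xi\,dy\,dv}{y^2},\qquad hi=\xi+y\,\frac{v+i}{1+v^2}.
\]
In them $\partial$ is a combination of $y\partial_\xi$, $y\partial_y$ and $\partial_v$, with coefficients polynomial in $v$. Let $b$ be as in Lemma \ref{lem:mixing}. Suppose that $g=\sqrt a\,h_1b^{-1}h_2^{-1}$ with $|v_1|,|v_2|\le1/2$, and put $T'=T+v_1v_2$. Multiplying out gives
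\begin{equation}\label{coords}
p_1=\frac{\sqrt a\,T'}{\sqrt{Ty_1y_2}},\qquad\theta_1=\xi_1+\frac{y_1v_2}{T'},\qquad\rho=-\xi_2-\frac{y_2v_1}{T'}.
\end{equation}
So for fixed $g$ with $p_1>0$ these pairs $(h_1,h_2)$ are parametrized by $(y_2,v_1,v_2)$, and $dh_2=T(T')^{-2}y_2^{-1}\,dy_2\,dv_1\,dv_2$. Fix a smooth $\phi$ supported in $[-1/2,1/2]$ with integral $1$, and define
\[
\Phi(h_1,h_2,\omega)=F(\sqrt a\,h_1b^{-1}h_2^{-1},\omega)\,\phi(\log K_2y_2)\phi(v_1)\phi(v_2)\,(T'/T)^2,
\]
extended by zero. Then
\begin{equation}\label{unfold}
F(g,\omega)=T\int_G\Phi(ghb/\sqrt a,h,\omega)\,dh .
\end{equation}

On the support of $\Phi$ we have $y_1\asymp1/K_1$ and $y_2\asymp 1/K_2$. By \eqref{coords}, $\Phi$ is obtained from a smooth function of $(h_1,\omega,\mathbf y)$, with bounded support in $\mathbf y\in\R^5$, by substituting
\[
\mathbf y=\big(\log K_2y_2,\ v_2,\ -\xi_2,\ \lambda(-\xi_2),\ \lambda'(-\xi_2)\big).
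\]
Applying up to twenty of the operators $\partial_{\mathbf y}$, $y_1\partial_{\xi_1}$, $y_1\partial_{y_1}$, $\partial_{v_1}$ to this function gives $O(A(\Re h_1i,\omega))$. Fourier inversion in $\mathbf y$ therefore yields
\[
\Phi(h_1,h_2,\omega)=\int_{\R^5}\Phi_{1,\zeta}(h_1,\omega)\Phi_{2,\zeta}(h_2)\,d\zeta,
\]
where $\Phi_{2,\zeta}$ is $e(\zeta\cdot\mathbf y)$ times a fixed cutoff in $\mathbf y$. The function $\Phi_{1,\zeta}$ is $U$-invariant and is supported where $C_0^{-1}\le K_1\Im h_1i\le C_0$. The function $\Phi_{2,\zeta}$ is supported where $h_2i\in\mathcal S(K_2)$. Moreover
\[
|\Phi_{1,\zeta}|+|\partial\Phi_{1,\zeta}|\ll(1+|\zeta|)^{-10}A(\Re h_1i,\omega),\qquad|\Phi_{2,\zeta}|+|\partial\Phi_{2,\zeta}|\ll1+|\zeta|.
\]

Form the series
\[
F_{1}(h,\omega)=\sum_{\gamma\in U\backslash\Gamma}\Phi_{1,\zeta}(\gamma h,\gamma\omega),\qquad F_{2}(h,\omega)=\sum_{\gamma\in\Gamma}\overline{\Phi_{2,\zeta}(\gamma h)}\,\one_{\gamma\omega=\omega_0}.
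\]
By \eqref{unfold} and unfolding, the sum in the lemma equals $T\int\langle\mathsf T_a\pi(b)F_1,F_2\rangle\,d\zeta$. We also unfold the norms. For $F_1$ we choose the representatives modulo $U$ so that $\Re hi$ and $\Re\gamma hi$ lie in $[0,1)$. This gives
\[
\|F_1\|_*^2\ll(1+|\zeta|)^{-20}I_1,\qquad\|F_2\|_*^2\ll(1+|\zeta|)^2I_2,
\]
and Lemma \ref{lem:mixing} produces the stated error term.

Since $\Gamma$ maps onto $\mathrm{SL}_2(\Z/\mathfrak q\Z)$, for every $g\in\mathcal M_a$ we have
\[
\Pi F_1(\,\cdot\,,g\omega_0)=\frac1{\operatorname{vol}(\Gamma\backslash G)}\int_{U\backslash G}\mathbb E_{\bar g}\Phi_{1,\zeta}(h_1,\bar g\omega_0)\,dh_1 .
\]
Substitute $h_1=g'hb$ and use \eqref{unfold} again. The main term becomes
\[
\frac{|\Gamma\backslash\mathcal M_a|}{\operatorname{vol}(\Gamma\backslash G)}\int_{U\backslash G}\mathbb E_{\bar g}F(\sqrt a\,g',\bar g\omega_0)\,dg'.
\]
Here $|\Gamma\backslash\mathcal M_a|\le a\tau_2(a)$, and $dg'$ is a constant multiple of $a^{-1}d\theta_1\,dp_1\,dp_2$ in the coordinates of $g=\sqrt a\,g'$.
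\end{proof}

The last lemma bounds the total mass of $\mu_K$ and the mass of two degenerate sets.

\begin{lemma}\label{lem:mass}
Let $K>0$. On the support of $\mu_K$ the entries of $\gamma$ are $O(1+K)$. Moreover:
\begin{enumerate}
\item the pairs with $\gamma_3=0$ have measure $O(K)$, and the others have measure $O(K^2)$;
\item the pairs with $\operatorname{tr}\gamma=\pm2$ have measure $O(K\log^2(2+K))$;
\item for an integer $r\ge1$ and a real $\Xi\ge1$, the pairs for which some $\xi\in r^{-1}\Z$ satisfies $|\xi-\Re z|\le\Xi/r$ and $\gamma\xi\in r^{-1}\Z$ have measure $O(\tau_2(r)^2\,\Xi K\log(2+K))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\gamma_3z+\gamma_4|\asymp1$, so $\gamma_3\ll K$. There are $O(1)$ matrices with $\gamma_3=0$, and $\mathcal S(K)$ has area $O(K)$. If $\gamma_3\ne0$ then $\gamma_4\ll|\gamma_3|$, and likewise $\gamma_1\ll|\gamma_3|$ on considering $\gamma^{-1}$. So the bottom row determines $\gamma$ up to $O(1)$ choices. It also confines $z$ to a set of area $O(K/|\gamma_3|)$. This proves (i) and the bound on the entries.

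If $\operatorname{tr}\gamma=\pm2$ and $\gamma_3\neq0$, then $\gamma_3\mid(\gamma_4\mp1)^2$. This leaves $O(t)$ values of $\gamma_4$, where $t^2$ is the largest square dividing $\gamma_3$. Summing over $\gamma_3$ gives (ii).

For (iii), fix the denominators $r_0,r_1\mid r$ of $\xi$ and $\gamma\xi$, and then fix $z$ and $\xi$. We have $\gamma_3\xi+\gamma_4=\pm r_1/r_0$. For each sign, $\gamma_3$ lies in one class modulo $r_0$ and determines $\gamma_4$. Since $\gamma_3(z-\xi)\pm r_1/r_0\ll1$, it also lies in an interval of length $O(1/|z-\xi|)$. So there are $O(1+1/(r_0|z-\xi|))$ matrices $\gamma$. The sum of this over $\xi$ is
\[
\ll\Xi+\frac1{\|r_0\Re z\|+r_0/K},
\]
where $\|\cdot\|$ is the distance to $\Z$. Now integrate over $z\in\mathcal S(K)$.
\end{proof}

\section{Preparation of the dispersion}

Assume the hypotheses of Theorem \ref{thm:main}. Each of \eqref{condA} and \eqref{condB} implies $N^4X^{\varepsilon}\le Q\le X^{4/7}$. In particular $N\le Q\le MX^{-1/4}$.

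For suitable complex numbers $c_q$ of modulus one we have $\Delta=\sum_m\alpha_m(\mathcal F(m)-\mathcal G(m))$, where
\[
\mathcal F(m)=\sum_{q\in\mathcal Q}c_q\sum_{\substack{n\sim N\\ mn\equiv a\md q}}\beta_n,\qquad\mathcal G(m)=\sum_{q\in\mathcal Q}\frac{c_q}{\varphi(q)}\sum_{\substack{n\sim N\\(mn,q)=1}}\beta_n.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{cauchy}
\Delta^2\le\|\boldsymbol\alpha\|_2^2\,M\,S(M),\qquad S(Y)=\frac1Y\sum_m\psi\Big(\frac mY\Big)|\mathcal F(m)-\mathcal G(m)|^2.
\end{equation}
We compare $S(M)$ with $S(Y_0)$, where $Y_0$ is the first of the numbers $2^iM$ that exceeds $X^3$. Note that $\mathcal F$ and, by M\"obius inversion, $\mathcal G$ are linear combinations of indicator functions of residue classes. The absolute values of the coefficients sum to at most $QNX^{o(1)}$ and $NX^{o(1)}$ respectively.

It follows that $S(Y_0)$ is, up to $O(1)$, a constant times the mean value of the periodic function $|\mathcal F-\mathcal G|^2$. We have
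\[
\mathcal F(m)-\mathcal G(m)=\sum_{f>1}\ \sideset{}{^*}\sum_{\chi\bmod f}\overline{\chi(a)}\chi(m)\sum_{v:\,fv\in\mathcal Q}\frac{c_{fv}}{\varphi(fv)}\one_{(m,v)=1}B_v(\chi).
\]
The terms with different $\chi$ are orthogonal, because they transform by different characters when $m$ is multiplied by a unit. The Cauchy--Schwarz inequality in $v$ gives $S(Y_0)\ll\LL\,\mathcal E(\boldsymbol\beta,\mathcal Q)+1$.

Next put $\Psi(y)=\psi(y)-\frac12\psi(y/2)$. This function is supported in $[1/2,5]$ and has integral zero, and
\[
S(Y)-S(2Y)=\frac1Y\sum_m\Psi\Big(\frac mY\Big)|\mathcal F(m)-\mathcal G(m)|^2.
\]
The sum of $\Psi(m/Y)$ over any residue class is $O(1)$. Hence the terms involving $\mathcal G$ contribute $O(QN^2X^{o(1)}/Y)$. In $|\mathcal F|^2$, the terms with $n_1=n_2$ contribute
\[
\ll\frac1Y\sum_{Y/2\le m\le5Y}\sum_{n\sim N}\tau_k(n)^2\tau_2(mn-a)^2\ll N\LL^{O_k(1)},
\]
by the Cauchy--Schwarz inequality and the moments of the divisor function; here $mn>|a|$. Summing over the scales, we obtain
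\begin{equation}\label{SM}
S(M)\ll\LL\,\mathcal E(\boldsymbol\beta,\mathcal Q)+N\LL^{O_k(1)}+N^2X^{-1/5}+\LL\max_{M\le Y\le X^3}\frac{|W(Y)|}Y,
\end{equation}
where
\[
W(Y)=\sum_{q_1,q_2\in\mathcal Q}c_{q_1}\overline{c_{q_2}}\sum_{n_1\ne n_2}\beta_{n_1}\overline{\beta_{n_2}}\sum_{\substack{mn_1\equiv a\md{q_1}\\ mn_2\equiv a\md{q_2}}}\Psi\Big(\frac mY\Big).
\]

\section{Study of $W(Y)$}

\subsection{Removing common factors}
We reduce $W(Y)$ to sums of the following shape, which we call \emph{model sums}. The data are:
\begin{itemize}
\item real numbers $2\le Z\le X$ and $1\le N,Q,Y\le X^4$;
\item coprime integers $1\le a\le ZYN$ and $1\le\nu\le Z$, and integers $\sigma,\sigma'$;
\item a set $\mathcal N$ of coprime pairs $\bn=(n,n')\in[N/Z,ZN]^2$, and for each $\bn$ an integer $t_\bn$ with $0<|t_\bn|\le ZN$ and $(nn',at_\bn)=1$;
\item smooth functions $\Psi_\bn$ supported in $[0,6]$, with $\Psi_\bn^{(j)}\ll_j1$ and $\int\Psi_\bn=0$;
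\item coefficients $|c_q|\le1$, supported on integers $q\sim Q$ coprime to $a$.
\end{itemize}
Put
\[
E_\bn(q,q_0)=\one_{(nq,n'q_0)=1}\sum_{\substack{nqr-n'q_0r'=at_\bn\\ (r,r')\equiv(a\sigma,a\sigma')\md\nu}}\Psi_\bn\Big(\frac{q_0r'}{nY}\Big),\qquad E=\sum_{\bn\in\mathcal N}E_\bn .
\]
The model sum is
\[
\mathcal B=\sum_{q_0\sim Q}\Big|\sum_qc_qE(q,q_0)\Big|.
\]

\begin{lemma}\label{lem:reduce}
In the setting of Section 3, let $M\le Y\le X^3$ and $1\le Z_0\le X^{\varepsilon/20}$. Then
\[
W(Y)\ll X^{o(1)}\big(YN^2Z_0^{-1}+Z_0^6\,\mathcal B\big)
\]
for a model sum $\mathcal B$ with $Z=2Z_0^2$, with the same $N$, and with parameters $a',Q',Y'$ satisfying $a'\le|a|$, $Q'\ge Q/Z_0$, $Y'\le Z_0Y$ and $Q'^2/Y'\le Q^2/Y$.
\end{lemma}

\begin{proof}
Put $\delta_0=(q_1,q_2)$, $\delta_i=(n_i,a)$ for $i=1,2$, and $\nu=(n_1/\delta_1,n_2/\delta_2)$. Given $m,n_1,n_2$ there are $X^{o(1)}$ pairs $q_1,q_2$. So the terms in which $\delta_1$, $\delta_2$ or $\nu$ exceeds $Z_0$ contribute $O(YN^2X^{o(1)}/Z_0)$. The same holds for $\delta_0>Z_0$, since $\delta_0$ divides $n_1-n_2\neq0$ and $m$ lies in one class modulo $\delta_0$.

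Fix these four numbers and write
\[
n_i=\delta_i\nu\tilde n_i,\qquad q_i=\delta_0\tilde q_i,\qquad a=a'[\delta_1,\delta_2],\qquad b_i=[\delta_1,\delta_2]/\delta_i.
\]
Then $(\nu\tilde n_i,a'b_i)=1$, and the two congruences say that
\begin{equation}\label{eqm}
m\nu\tilde n_i=\delta_0\tilde q_ir_i+a'b_i\qquad(i=1,2)
\end{equation}
with $r_i\in\Z$. This forces $(\nu\tilde n_i,q_i)=1$, and hence $(\tilde n_2\tilde q_1,\tilde n_1\tilde q_2)=1$. Eliminating $m$, and using $(\delta_0,a')=1$, we find that $b_2\tilde n_1-b_1\tilde n_2=\delta_0t$ for an integer $t$, and that
\begin{equation}\label{eqdet}
\tilde n_2\tilde q_1r_1-\tilde n_1\tilde q_2r_2=a't.
\end{equation}
Here $t\ne0$ since $n_1\ne n_2$, and $(t,\tilde n_1\tilde n_2)=1$.

Fix also the classes of $q_1,q_2$ modulo $\nu$. Then \eqref{eqm} gives $r_i\equiv-a'b_i\overline{q_i}\md\nu$. Conversely, let $r_1,r_2$ satisfy these congruences and \eqref{eqdet}. The right-hand sides of \eqref{eqm} are then multiples of $\nu$ in the ratio $\tilde n_1:\tilde n_2$, so they define a unique integer $m$. Finally
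\[
\frac mY=\frac{\tilde q_2r_2}{\tilde n_2Y'}+\frac a{n_2Y},\qquad\text{where } Y'=\frac{\nu Y}{\delta_0}\text{ and }\Big|\frac a{n_2Y}\Big|\le\frac13 .
\]
So each of the at most $Z_0^6$ pieces of $W(Y)$ is bounded by $X^{o(1)}$ times a model sum. It has $Q'=Q/\delta_0$ and $\bn=(\tilde n_2,\tilde n_1)$, and $\Psi_\bn$ is a translate of $\Psi$ multiplied by $\beta_{n_1}\overline{\beta_{n_2}}/\max_n|\beta_n|^2$. If $a'<0$ we change the signs of $a'$, $t$, $\sigma$ and $\sigma'$.
\end{proof}

From here to the end of Section 5, the letters $a,Q,Y$ refer to a model sum. We write $F\lesssim F'$ for $F\ll X^{o(1)}Z^CF'$ with an absolute constant $C$. Put
\[
H=\frac{Q^2}{YN},\qquad\mathcal R_s(P)=\frac{P^2a^{\vartheta}}Q+\Big(\frac{P^2N^{7s/25}}Q\Big)^{25/32}\quad(s=1,2).
\]

\begin{proposition}\label{prop:model}
\begin{enumerate}
\item If $H\le N$, then $\mathcal B\lesssim YN^2\big(H/N+\mathcal R_1(N^2)\big)^{1/2}$.
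\item If $\max(\LL^5,H/N)\le L\le X$ and $\mathcal R_2(L^3N^4)\le1$, then
\[
\mathcal B\lesssim YN^2\Big(\frac H{LN}+\mathcal R_2(L^3N^4)\Big)^{1/4}.
\]
\end{enumerate}
\end{proposition}

\subsection{Passing to matrices}\label{sec:types}
We need to describe both a single factor $E_\bn$ and a product of two such factors. Let $s\in\{1,2\}$ be the number of factors.

For $s=2$, fix $2\le L\le X$ and a set $\mathcal P$ of primes $\ell\sim L$ which divide neither $a$ nor any of the numbers $nn't_\bn$. Fix also a positive integer $\delta$ coprime to $a$, a positive integer $d_0\mid a^\infty$, and $D\ge1$ with $\delta D\le L$. A \emph{type} is a tuple $\tau=(d,\ell_1,\ell_2,\bn_1,\bn_2)$ with $\bn_i\in\mathcal N$, with $\ell_1\ne\ell_2$ in $\mathcal P$, and with
\[
d=d_0d_1,\qquad(d_1,a)=1,\qquad D\le d<2D,\qquad\delta d\le L.
\]
For $s=1$ a type is just a pair $\bn_1\in\mathcal N$, and we set $L,D,\delta,d,d_0,d_1,\ell_1,\ell_2$ all equal to $1$.

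In what follows $1\le i\le s$. We write $\bn_i=(n_i,n_i')$ and $t_i=t_{\bn_i}$, and put
\[
m_1=n_1n_1'\ell_2,\qquad m_2=n_2n_2'\ell_1,\qquad\Psi_1=\Psi_{\bn_1},\qquad\Psi_2=\overline{\Psi_{\bn_2}}.
\]
Note that $(m_i,at_i)=1$.

Let $R=\Z[1/a]$ and let $\mathbf e_1,\mathbf e_2$ be the standard basis of $R^2$. Put $\bv_0=(\ell_1,-\ell_2)$ and $\bv_i=\delta d\,\mathbf e_i$, and define
\[
\Lambda_0=dR^2+R\bv_0,\qquad\Lambda_i=Rn_i\bv_i+Rn_i'\bv_0,\qquad \mathcal C_i=\sigma n_i\bv_i-\sigma'n_i'\bv_0+\nu\Lambda_i.
\]
Then $[R^2:\Lambda_0]=d_1$ and $[\Lambda_0:\Lambda_i]=\delta m_i$. Choose one modulus $\mathfrak q$, coprime to $a$, which is divisible by all the numbers $\nu\delta d_1m_i$. The sets above may be viewed as subsets of $(\Z/\mathfrak q\Z)^2$. Let $\omega_\tau=(\Lambda_0,(\Lambda_i,\mathcal C_i)_{i\le s})$, and let $\Omega_\tau$ be its orbit under $\mathrm{GL}_2(\Z/\mathfrak q\Z)$.

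Call $\omega=(\Lambda_0',(\Lambda_i',\mathcal C_i')_{i\le s})\in\Omega_\tau$ \emph{admissible} if $\Lambda_0'=R\times dR$ and the second coordinate maps each $\Lambda_i'$ onto $dR$. In that case
\begin{equation}\label{hermite}
\Lambda_i'=\{(j,dy):\ j,y\in R,\ j\equiv b_iy\md{\delta m_i}\}
\end{equation}
for a unique class $b_i$ modulo $\delta m_i$. The set
\[
\mathcal J_i(\omega)=\{j\in\Z:(j,dt_i)\in\mathcal C_i'\}
\]
is then empty or is one residue class modulo $\nu\delta m_i$.

To a real matrix $g$ of determinant $a$ we attach the numbers
\[
q_i=\delta p_i,\qquad q_0=(\ell_1p_1-\ell_2p_2)/d.
\]
For admissible $\omega$ define
\begin{equation}\label{defF}
F_\tau(g,\omega)=\prod_{i\le s}\Big\{\psi\Big(\frac{q_0}Q\Big)\psi\Big(\frac{q_i}Q\Big)\sum_{j\in\mathcal J_i(\omega)}\Psi_i\Big(\frac{q_0p_i}{m_iY}(dt_i\theta_i-j)\Big)\Big\},
\end{equation}
and put $F_\tau(g,\omega)=0$ otherwise. Observe that $F_\tau(\mathsf ug,\mathsf u\omega)=F_\tau(g,\omega)$.

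\begin{lemma}\label{lem:identity}
Let $g\in\mathcal M_a$ satisfy $(p_1,p_2)=1$, $d_0\mid\ell_1p_1-\ell_2p_2$, and $(p_i,a)=1$ for $i\le s$. If $q_0\notin\Z$ then $F_\tau(g,g\omega_\tau)=0$. If $q_0\in\Z$, then $F_\tau(g,g\omega_\tau)$ is the product over $i\le s$ of
\[
\psi(q_0/Q)\,\psi(q_i/Q)\,E_{\bn_i}(q_i,q_0),
\]
the factor with $i=2$ being conjugated.
\end{lemma}

\begin{proof}
The second coordinates of $g\bv_0$ and $g\bv_i$ are $dq_0$ and $dq_i$. So $g\Lambda_0=R\times dR$ if and only if $d_1\mid\ell_1p_1-\ell_2p_2$, that is, $q_0\in\Z$. Assume this. As $(n_iq_i,a)=1$, admissibility then means that $(n_iq_i,n_i'q_0)=1$ for each $i$.

Take $i=1$; the case $i=2$ is symmetric. Rational solutions of $n_1q_1r-n_1'q_0r'=at_1$ correspond bijectively to rational numbers $j$ through
\[
n_1r\bv_1-n_1'r'\bv_0=ag^{-1}(j,dt_1)=(p_2j-u_2dt_1,\ u_1dt_1-p_1j).
\]
The second coordinate gives $n_1'\ell_2r'=p_1(dt_1\theta_1-j)$, so the arguments of $\Psi_1$ agree.

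Suppose that $r,r'$ are integers in the required classes modulo $\nu$. Then $(j,dt_1)\in g\mathcal C_1$, and $j\in\Z$ because $p_1j$ and $p_2j$ are integers. Conversely let $j\in\mathcal J_1(g\omega_\tau)$. Then $r,r'$ lie in $R$, in the required classes. Since $n_1'\ell_2r'\in\Z$ and $(n_1'\ell_2,a)=1$, we have $r'\in\Z$. Then $n_1q_1r\in\Z$, and so $r\in\Z$.
\end{proof}

The heart of the proof is the following estimate, which we establish in Section 5.

\begin{proposition}\label{prop:ms}
Let $|c(\tau)|\le1$, and put
\[
V_s=\sum_{g\in U\backslash\mathcal M_a}\Big|\sum_\tau c(\tau)F_\tau(g,g\omega_\tau)\Big|^2,\qquad J=\frac{LN}H.
\]
If $L^3N^{2s}\le P\le X^{20}$ and $P^2\ge N^{2s}H$, then
\[
V_s\lesssim Q^2\big(J(1+J)^{2s-2}+(1+J)^{2s}\mathcal R_s(P)\big).
\]
\end{proposition}

\subsection{Amplification}
We deduce Proposition \ref{prop:model}. Every coprime pair $(p_1,p_2)$ is the bottom row of exactly one element of $U\backslash\mathcal M_a$. So Lemma \ref{lem:identity} with $s=1$ and $(p_1,p_2)=(q,q-q_0)$, together with Proposition \ref{prop:ms}, gives
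\begin{equation}\label{HS}
\sum_{q,q_0}|c_q|^2\psi\Big(\frac{q_0}Q\Big)^2|E(q,q_0)|^2\lesssim Q^2\Big(\frac NH+\Big(1+\frac NH\Big)^2\mathcal R_1(P)\Big)
\end{equation}
whenever $N^2\le P\le X^{20}$ and $P^2\ge N^2H$. Since $Q^2N/H=YN^2$, part (i) follows from the Cauchy--Schwarz inequality with $P=N^2$.

For part (ii) we make two preliminary splittings. First, we may assume that $c_q$ is supported in an interval whose endpoints have ratio $11/10$. Second, divide the primes in $(L,11L/10]$ not dividing $a$ into $\lceil C\LL\rceil$ classes of nearly equal size, with $C$ a large constant. Each number $nn't_\bn$ is coprime to all the primes of some class. After splitting $\mathcal N$ accordingly, we have a set $\mathcal P$ as in \S\ref{sec:types} with $|\mathcal P|\gg L/\LL^2$. At least half of its primes do not divide a given $q_0\ll Q$.

Sum over these primes $\ell$, group the pairs $(\ell,q)$ by the class of $\ell q$ modulo $q_0$, and apply the Cauchy--Schwarz inequality. This gives
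\begin{equation}\label{amp}
\mathcal B^2\lesssim\frac{Q^2}{L^2}\sum_{q_0}\psi\Big(\frac{q_0}Q\Big)^2\sum_{\substack{\ell_1q_1\equiv\ell_2q_2\md{q_0}\\ \ell_1,\ell_2\in\mathcal P,\ (\ell_1\ell_2,q_0)=1}}c_{q_1}\overline{c_{q_2}}\,E(q_1,q_0)\overline{E(q_2,q_0)}.
\end{equation}
Write the sum as $\Sigma_0+2\Re\Sigma_1$, where $\Sigma_0$ contains the terms with $\ell_1q_1=\ell_2q_2$ and $\Sigma_1$ those with $\ell_1q_1>\ell_2q_2$. Put $J=LN/H\ge1$ and $\mathcal R=\mathcal R_2(L^3N^4)$.

By the divisor bound, $\Sigma_0$ is at most $LX^{o(1)}$ times the left-hand side of \eqref{HS}. We take $P=LN^2$ there. Since $1+N/H\le2J$ and $L\mathcal R_1(LN^2)\le\mathcal R$, we get
\[
\Sigma_0\lesssim Q^2(J+J^2\mathcal R).
\]

In $\Sigma_1$ put $\delta=(q_1,q_2)$ and $q_i=\delta p_i$. In a non-zero term $(q_1q_2,q_0)=1$, so
\[
\ell_1p_1-\ell_2p_2=dq_0
\]
with an integer $d\ge1$. Also $\delta d<L$, because $\ell_1q_1-\ell_2q_2\le0.42LQ$ and $q_0\ge Q/2$. If $\ell_1=\ell_2$, this prime would divide $q_0$, which is excluded. If $\ell_1\ne\ell_2$, the condition $(\ell_1\ell_2,q_0)=1$ follows from $(q_1q_2,q_0)=1$ and may be dropped.

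Fix $\delta$, the dyadic range $D$ of $d$, and the part $d_0$ of $d$ composed of primes dividing $a$. There are $X^{o(1)}$ choices of $D$ and $d_0$. By Lemma \ref{lem:identity} the corresponding part of $\Sigma_1$ is
\[
\sum_{(p_1,p_2)=1}c_{\delta p_1}\overline{c_{\delta p_2}}\sum_\tau\one_{\ell_1p_1\equiv\ell_2p_2\md{d_0}}\,F_\tau(g,g\omega_\tau).
\]
The numbers $\ell_ip_i$ are coprime to $d_0$, so we may detect the congruence by an average over the Dirichlet characters modulo $d_0$. By the Cauchy--Schwarz inequality this part is $O(Q\delta^{-1}V_2^{1/2})$, with $c(\tau)=\chi(\ell_1)\overline{\chi(\ell_2)}$ for some $\chi$. We apply Proposition \ref{prop:ms} with $P=L^3N^4$ and sum over $\delta$, to find
\[
\Sigma_1\lesssim Q^2J^2(J^{-1}+\mathcal R)^{1/2}.
\]
As $Q^2J/L=YN^2$, part (ii) follows from \eqref{amp}. \qed

\section{Study of $V_s$}

We now prove Proposition \ref{prop:ms}. The number of types is $\lesssim DL^2N^{2s}\le P/\delta$.

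\subsection{Applying the counting lemma}
We choose $K_1$ and $K_2$ in the ranges
\begin{equation}\label{Kranges}
\frac{DN}{Z\delta J}\le K_1\le\frac{P^2}{N^{2s}},\qquad\frac L{\delta D}\le K_2\le\frac{P^2}{\delta^2}.
\end{equation}
Both ranges are non-empty, since $\delta D\le L\le P$ and $LN/J=H\le P^2/N^{2s}$. The product of the lower limits is $H/(Z\delta^2)$, and this is at most $Q^2/(a\delta^2)$ because $a\le ZYN$. We may therefore arrange that $K_1K_2$ is the smaller of $Q^2/(a\delta^2)$ and the product of the upper limits. Define $T\ge1$ by $aTK_1K_2=(Q/\delta)^2$. Then
\begin{equation}\label{aT}
aT=\max\big(a,\ Q^2N^{2s}P^{-4}\big).
\end{equation}

Expand the square in $V_s$. For each pair of types $\tau,\tau'$ we apply Lemma \ref{lem:count} to $F=F_\tau\overline{F_{\tau'}}$, with $\Omega=\Omega_\tau\times\Omega_{\tau'}$, $\omega_0=(\omega_\tau,\omega_{\tau'})$ and $Q_*=Q/\delta$. We take
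\[
\lambda(\rho)=\frac{\ell_1-\ell_2\rho}{\delta d}=\frac{q_0}{q_1},
\]
and define $\lambda'$ in the same way from $\tau'$. The function $f$ is obtained by substituting $p_1=Q_*e^{w_1}$, $p_2=p_1w_2$ and $q_0=\delta p_1w_3$ in \eqref{defF}, with $w_4$ in place of $w_3$ for $\tau'$. When $s=1$ we insert a redundant cutoff in $w_2$.

Since $\theta_2=\theta_1-a/(p_1p_2)$, the argument of $\Psi_i$ in \eqref{defF} is
\[
\frac{q_0p_i}{m_iY}(dt_i\theta_1-j)-\one_{i=2}\,\frac{a\,dt_2q_0}{m_2Yp_1}.
\]
On the support of the cutoffs, the coefficient $q_0p_i/(m_iY)$ is within a factor $Z^{O(1)}$ of $1/(\delta J)$, and the last term is $\lesssim a/(YN)\lesssim1$. So only integers with $|j-dt_i\theta_1|\lesssim\delta J$ contribute. Each derivative in $\bw$ costs a factor $\lesssim1$, and each derivative in $\theta_1$ costs a factor $\lesssim DN/(\delta J)\lesssim K_1$. A shift of $\theta_1$ by $C_0/K_1$ changes $dt_i\theta_1$ by $\lesssim\delta J$.

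Hence, for some $\Xi$ with $1\le\Xi\lesssim\delta(1+J)$, the hypothesis of Lemma \ref{lem:count} holds with $A\lesssim A_\tau A_{\tau'}$, where
\[
A_\tau(\theta,\omega)=\one_{\omega\text{ admissible}}\prod_{i\le s}\#\{j\in\Z:\ (j,dt_i)\in\Lambda_i',\ |j-dt_i\theta|\le\Xi\}.
\]
Let $V^{\rm MT}$ be the sum of the main terms. The Cauchy--Schwarz inequality over the pairs $\tau,\tau'$ gives
\begin{equation}\label{Verr}
V_s-V^{\rm MT}\lesssim(aT)^{1/2+\vartheta}\Big(\int S_1^2\,d\mu_{K_1}\Big)^{1/2}\Big(\int S_2^2\,d\mu_{K_2}\Big)^{1/2},
\end{equation}
where
\[
S_1(\gamma,z)=\sum_\tau\sum_{\omega\in\Omega_\tau}A_\tau(\Re z,\omega)A_\tau(\Re\gamma z,\gamma\omega),\qquad S_2(\gamma)=\#\{\tau:\gamma\omega_\tau=\omega_\tau\}.
\]
Each of these involves one type at a time. Common factors of the moduli of $\tau$ and $\tau'$ therefore play no role in the error term.

\subsection{The main term}
The average over $\bar g$ is invariant under $\bar g\mapsto\mathsf u\bar g$. So the integrand of the main term has period $1$ in $\theta_1$, and we may replace the integral over $[0,1]$ by the mean value over $\theta_1\in\R$. We compute this mean for fixed $\bar g,p_1,p_2$.

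By Poisson summation, the sum over $j$ in \eqref{defF} has the form
\[
\sum_{h\in\Z}\kappa_{h}\,e\Big(\frac{hdt_i\theta_1}{\nu\delta m_i}\Big),\qquad|\kappa_h|\le\frac Y{\nu q_0q_i}\Big|\widehat{\Psi_i}\Big(\frac{hY}{\nu q_0q_i}\Big)\Big|.
\]
We have $\kappa_0=0$, since $\Psi_i$ has integral zero. Put $B=X^\epsilon\nu Q^2/Y$, with $\epsilon$ arbitrarily small. The terms with $|h|>B$ are negligible, and the others have $\kappa_h\lesssim1/B$. Note that $LN^2/B\le J$.

Let $d'=d_0d_1'$ belong to $\tau'$. If $\bar g\omega_\tau$ and $\bar g\omega_{\tau'}$ are both admissible, the bottom row of $\bar g$ is determined up to a scalar modulo $[d_1,d_1']$. This happens for a proportion at most $1/[d_1,d_1']$ of the matrices $\bar g$. Let $r(\xi)$ be the number of choices of $\ell_i$, $\bn_i$ and $0<|h_i|\le B$, for $i\le s$, with $\sum_{i\le s}h_it_i/m_i=\xi$. Then, apart from the negligible terms,
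\[
V^{\rm MT}\lesssim\frac{Q^2}{B^{2s}}\sum_{d,d'}\frac1{[d_1,d_1']}\sum_{\xi}r\Big(\frac\xi d\Big)r\Big(\frac\xi{d'}\Big)\lesssim\frac{Q^2}{B^{2s}}\sum_\xi r(\xi)^2.
\]

The last sum counts solutions of an equation $\sum_{i\le2s}\pm h_it_i/m_i=0$. Each value $m_i\lesssim LN^2$ arises in $X^{o(1)}$ ways, and $(t_i,m_i)=1$. Put $m_i^*=m_i/(m_i,m_{i+1}\cdots m_{2s})$. Then $h_1$ is a non-zero multiple of $m_1^*$. For $1<i<2s$ the earlier variables determine $h_i$ modulo $m_i^*$, and they determine $h_{2s}$ exactly. So for fixed moduli the number of solutions is
\[
\ll\frac B{m_1^*}\prod_{1<i<2s}\Big(1+\frac B{m_i^*}\Big).
\]
We sum over $m_1,m_2,\ldots$ in this order, using $\sum_{m\le y}(m,l)/m\ll\tau_2(l)\log2y$. This gives $\sum_\xi r(\xi)^2\lesssim B(LN^2+B)^{2s-2}LN^2$, and hence
\begin{equation}\label{VMT}
V^{\rm MT}\lesssim Q^2J(1+J)^{2s-2}.
\end{equation}

\subsection{The sum $S_2$}
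Suppose that $\operatorname{tr}\gamma\ne\pm2$. Then $\gamma$ has no rational eigenvector, so the integral quadratic form $\mathfrak f(\bv)=\det(\bv,\gamma\bv)$ has no non-trivial rational zero. If $\gamma$ preserves a lattice $\Lambda\subset R^2$, then $[R^2:\Lambda]$ divides $\mathfrak f(\bv)$ for every $\bv\in\Lambda\cap\Z^2$.

Let $\gamma\omega_\tau=\omega_\tau$. We apply this remark to $\bv_0\in\Lambda_0$ and to the two generators of $\Lambda_i$, and get
\[
d_1\mid\mathfrak f(\bv_0),\qquad m_i\mid(n_i\delta d)^2\,\mathfrak f(\mathbf e_i),\qquad m_i\mid n_i'^2\,\mathfrak f(\bv_0).
\]
When $s=2$ it follows that $\ell_2\mid\mathfrak f(\mathbf e_1)$ and $\ell_1\mid\mathfrak f(\mathbf e_2)$. So there are $X^{o(1)}$ choices of $\bv_0$, and then $X^{o(1)}$ choices of $d$. Since $(n_i,n_i')=1$, we also have $n_i'\mid(\delta d)^2\mathfrak f(\mathbf e_i)$ and $n_i\mid\mathfrak f(\bv_0)$. Thus $S_2(\gamma)\lesssim1$.

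If $\operatorname{tr}\gamma=\pm2$ we bound $S_2$ by the number of types. By Lemma \ref{lem:mass} and \eqref{Kranges},
\begin{equation}\label{S2}
\int S_2^2\,d\mu_{K_2}\lesssim K_2^2+(P/\delta)^2K_2\ll(P/\delta)^2K_2 .
\end{equation}

\subsection{The sum $S_1$}
Fix $(\gamma,z)$. If $\omega$ and $\gamma\omega$ are both admissible, then $\gamma$ preserves $\Lambda_0'=R\times dR$, so $d_1\mid\gamma_3$. The lattices in $\omega$ determine its cosets up to $\nu^{2s}$ choices. Therefore
\[
S_1(\gamma,z)\lesssim\sum_{d:\ d_1\mid\gamma_3}\mathcal A_d^{\,s},
\]
where $\mathcal A_d$ counts the data belonging to one index $i$. These are $\bn$, $\ell$, a lattice $\Lambda'$, and integers $j,j'$. Writing $t=t_\bn$ and $m=nn'\ell$, the conditions are that $\Lambda'$ and $\gamma\Lambda'$ both have the form \eqref{hermite}, say with classes $b$ and $b'$ modulo $\delta m$, and that
\[
(j,dt)\in\Lambda',\quad(j',dt)\in\gamma\Lambda',\quad|j-dt\,\Re z|\le\Xi,\quad|j'-dt\,\Re\gamma z|\le\Xi.
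\]
We make three observations.

First, fix $t$ and the class of $b$ modulo $\delta$. This class determines $\Lambda'+\delta\Lambda_0'$, hence its image under $\gamma$, and hence $b'$ modulo $\delta$. So $j$ and $j'$ lie in fixed classes modulo $\delta$, and each takes $\lesssim1+J$ values.

Second, if also $j$ and $m$ are fixed, then $\Lambda'$ is determined. Indeed $bt\equiv j\md{\delta m}$, the class of $b$ modulo $\delta$ is known, and $(t,m)=1$.

Third, the vectors $\gamma(j,dt)$ and $(j',dt)$ both lie in $\gamma\Lambda'$. So $m$ divides their determinant, which is an integer of size $X^{O(1)}$.

The first two observations give $\mathcal A_d\lesssim\delta(1+J)^2LN^2$, and so
\begin{equation}\label{S1triv}
S_1(\gamma,z)\lesssim\delta^s(1+J)^{2s}P.
\end{equation}
We use this when $\gamma_3=0$.

Now let $\gamma_3\ne0$, so that $d$ takes $X^{o(1)}$ values. If the determinant is non-zero, we choose $t$, $b\bmod\delta$, $j$ and $j'$, and then there are $X^{o(1)}$ choices of $\bn$ and $\ell$. If it is zero, then $\gamma$ maps $j/(dt)$ to $j'/(dt)$. In that case $j$ determines $j'$, and $(\gamma,z)$ lies in the set of Lemma \ref{lem:mass}(iii) with $r=d|t|$. Let $\mathcal D_d(\gamma,z)$ be the number of $\bn\in\mathcal N$ for which $(\gamma,z)$ lies in this set. We have shown that
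\[
\mathcal A_d\lesssim\delta(1+J)^2N+\delta(1+J)L\,\mathcal D_d.
\]
We have $\mathcal D_d\lesssim N^2$, and Lemma \ref{lem:mass}(iii) gives $\int\mathcal D_d\,d\mu_{K_1}\lesssim N^2\delta(1+J)K_1$. Since $\delta D\le L$,
\[
\sum_d\int(L\mathcal D_d)^{2s}\,d\mu_{K_1}\lesssim L^{2s+1}N^{4s}(1+J)K_1\le(1+J)P^2K_1.
\]
Together with \eqref{S1triv}, Lemma \ref{lem:mass}(i) and \eqref{Kranges}, this yields
\begin{equation}\label{S1}
\int S_1^2\,d\mu_{K_1}\lesssim\delta^{2s}(1+J)^{4s}\big(N^{2s}K_1^2+P^2K_1\big)\ll\delta^{2s}(1+J)^{4s}P^2K_1.
\end{equation}

\subsection{Conclusion}
Insert \eqref{S2} and \eqref{S1} into \eqref{Verr}, and recall that $(aTK_1K_2)^{1/2}=Q/\delta$. We obtain
\[
V_s-V^{\rm MT}\lesssim\delta^{s-2}(1+J)^{2s}QP^2(aT)^{\vartheta}.
\]
Now $1-2\vartheta=25/32$ and $2\vartheta/(1-2\vartheta)=7/25$. So \eqref{aT} gives $P^2(aT)^\vartheta\le Q\,\mathcal R_s(P)$. With \eqref{VMT}, this proves Proposition \ref{prop:ms}. \qed

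\section{Proof of Theorems \ref{thm:main} and \ref{thm:prime}}

We return to the notation of Section 3. Let $\mathcal B$ be the model sum given by Lemma \ref{lem:reduce}. Its parameter $H$ is at most $Q^2/X$.

If \eqref{condB} holds, then $H/N\le X^{-\varepsilon}$ and $\mathcal R_1(N^2)\ll(Z_0X^{-\varepsilon})^{25/32}$. In this case we use Proposition \ref{prop:model}(i).

If \eqref{condA} holds, we take
\[
L=X^{\varepsilon/10}\Big(1+\frac{Q^2}{XN}\Big),\qquad\text{so that}\qquad(L^3N^4)^2=X^{3\varepsilon/5}N^2\Big(N+\frac{Q^2}X\Big)^6.
\]
Then $H/(LN)\le X^{-\varepsilon/10}$ and $\mathcal R_2(L^3N^4)\ll(Z_0X^{-2\varepsilon/5})^{25/32}\le X^{-\varepsilon/4}$. In this case we use Proposition \ref{prop:model}(ii).

In both cases, for an absolute constant $C$,
\[
W(Y)\ll YN^2X^{o(1)}\big(Z_0^{-1}+Z_0^CX^{-\varepsilon/40}\big).
\]
Choose $Z_0=X^{2\eta}$, with $\eta$ a sufficiently small multiple of $\varepsilon$. Then $W(Y)\ll YN^2X^{-\eta}$, and Theorem \ref{thm:main} follows from \eqref{cauchy} and \eqref{SM}.

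If $\mathcal Q$ consists of primes, only $v=1$ occurs in $\mathcal E(\boldsymbol\beta,\mathcal Q)$. The large sieve \cite[Theorem 7.13]{IK} and the inequality $N\le Q$ give
\[
\mathcal E(\boldsymbol\beta,\mathcal Q)\ll Q^{-2}(Q^2+N)\|\boldsymbol\beta\|_2^2\ll N\LL^{O_k(1)}.
\]
Since $\|\boldsymbol\alpha\|_2^2\ll M\LL^{O_k(1)}$, Theorem \ref{thm:prime} follows. \qed

\section{Proof of Corollary \ref{cor:main}}

We may assume that $\varepsilon$ is small. Let $\mathcal Q$ be the set of all $q\sim Q$ coprime to $a$. Note that $x\asymp X$ and $|a|\le X/3$.

We first remove the condition $x<mn\le2x$. Split $(N,2N]$ into $O(\LL^B)$ intervals $(N',N'']$ with $N''\le(1+\LL^{-B})N'$. On each of them replace the condition by $x<mN'\le2x$, which can be absorbed into $\boldsymbol\alpha$. This affects only products $mn$ within $O(x\LL^{-B})$ of $x$ or $2x$. By Shiu's theorem \cite{Shiu} the total error is $O(x\LL^{2k-B})$. The restriction of $\boldsymbol\beta$ to an interval is again Siegel--Walfisz. It therefore suffices to show that $\Delta\ll_AX\LL^{-A}$ for every $A$.

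Since $\log N\ge(\log x)^\varepsilon$, the Siegel--Walfisz condition gives
\begin{equation}\label{SW}
B_v(\chi)\ll_Af\,\tau_k(v)N\LL^{-A}
\end{equation}
for primitive $\chi$ of conductor $f>1$, after increasing $k$ if necessary. We use this for $f\le\LL^B$, and the large sieve on dyadic ranges of larger $f$. As $B$ is arbitrary, we get $\mathcal E(\boldsymbol\beta,\mathcal Q)\ll_AN^2\LL^{-A}$. So Theorem \ref{thm:main} gives the required bound whenever it applies. Put $\varepsilon'=\varepsilon/20$. There are three cases.

\smallskip
\emph{Case 1: $Q\le X^{1/2-\varepsilon'}$.} This is the classical range. Define $A_v(\chi)$ from $\boldsymbol\alpha$ as $B_v(\chi)$ is defined from $\boldsymbol\beta$. Then
\[
\Delta\le\sum_{v\le2Q}\frac1{\varphi(v)}\sum_{1<f\le2Q}\frac1{\varphi(f)}\ \sideset{}{^*}\sum_{\chi\bmod f}|A_v(\chi)B_v(\chi)|.
\]
The terms with $f\le\LL^B$ are acceptable by \eqref{SW}. By the large sieve the others contribute
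\[
\ll\LL^{O_k(1)}X^{1/2}\big(Q+M^{1/2}+N^{1/2}+X^{1/2}\LL^{-B}\big),
\]
which is also acceptable.

\smallskip
\emph{Case 2: $Q>X^{1/2-\varepsilon'}$ and $N\ge Q^2X^{-1+\varepsilon'}$.} Under (i) or (ii) we have $N^4\le x^{25/64-4\varepsilon}$ and $|a|^{7/64}+N^{7/25}\ll x^{7/64}$. Under (iii) we have $N^{107/25}\le x^{1/2-4\varepsilon}$ and $N^4|a|^{7/64}\le x^{50/107+7/256-4\varepsilon}$. So always
\[
N^4\big(|a|^{7/64}+N^{7/25}\big)\ll x^{1/2-4\varepsilon},
\]
and \eqref{condB} holds with $\varepsilon'$ in place of $\varepsilon$.

\smallskip
\emph{Case 3: $N<Q^2X^{-1+\varepsilon'}$.} The left-hand side of \eqref{condA}, divided by $Q$, is
\[
\ll X^{6\varepsilon'-6}\,Q^{11}N^2\big(|a|^{7/64}+N^{14/25}\big).
\]
Under (i) this is $\ll X^{6\varepsilon'-\varepsilon}$. Under (ii) it is
\[
\ll X^{8\varepsilon'-8+7/64}Q^{15}\ll X^{8\varepsilon'-15\varepsilon}.
\]
Under (iii) it is
\[
\ll X^{9\varepsilon'}\big(Q^{15}X^{-8+7/256}+Q^{403/25}X^{-214/25}\big)\ll X^{9\varepsilon'-15\varepsilon}.
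\]
So \eqref{condA} holds with $\varepsilon'$ in place of $\varepsilon$. This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BC}
S.~Bettin and V.~Chandee.
Trilinear forms with Kloosterman fractions.
\emph{Adv. Math.}, 328:1234--1262, 2018.

\bibitem{BFI}
E.~Bombieri, J.~B. Friedlander, and H.~Iwaniec.
Primes in arithmetic progressions to large moduli.
\emph{Acta Math.}, 156:203--251, 1986.

\bibitem{DI}
J.-M. Deshouillers and H.~Iwaniec.
Kloosterman sums and Fourier coefficients of cusp forms.
\emph{Invent. Math.}, 70:219--288, 1982.

\bibitem{DRZ}
A.~Dong, N.~Robles, and D.~Zeindler.
Bilinear forms with Kloosterman fractions and applications.
Preprint, arXiv:2601.00292, 2026.

\bibitem{DFI}
W.~Duke, J.~Friedlander, and H.~Iwaniec.
Bilinear forms with Kloosterman fractions.
\emph{Invent. Math.}, 128:23--43, 1997.

\bibitem{Fo84}
\'E.~Fouvry.
Autour du th\'eor\`eme de Bombieri--Vinogradov.
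\emph{Acta Math.}, 152:219--244, 1984.

\bibitem{Fo87}
\'E.~Fouvry.
Autour du th\'eor\`eme de Bombieri--Vinogradov. II.
\emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 20:617--640, 1987.

\bibitem{FR}
\'E.~Fouvry and M.~Radziwi\l\l.
Level of distribution of unbalanced convolutions.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 55:537--568, 2022.

\bibitem{Green}
B.~Green.
A note on multiplicative functions on progressions to large moduli.
\emph{Proc. Roy. Soc. Edinburgh Sect. A}, 148:63--77, 2018.

\bibitem{GM}
L.~Grimmelt and J.~Merikoski.
Weighted averages of $\mathrm{SL}_2(\R)$ automorphic kernel, Part I: non-oscillatory functions.
Preprint, arXiv:2505.00489, 2025.

\bibitem{IK}
H.~Iwaniec and E.~Kowalski.
\emph{Analytic number theory}.
American Mathematical Society, Providence, RI, 2004.

\bibitem{KS}
H.~H. Kim and P.~Sarnak.
Refined estimates towards the Ramanujan and Selberg conjectures.
Appendix 2 to H.~H. Kim, Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$.
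\emph{J. Amer. Math. Soc.}, 16:139--183, 2003.

\bibitem{Pa}
A.~Pascadi.
Sums of Kloosterman fractions and applications.
Preprint, arXiv:2611.34917, 2026.

\bibitem{SX}
P.~Sarnak and X.~Xue.
Bounds for multiplicities of automorphic representations.
\emph{Duke Math. J.}, 64:207--227, 1991.

\bibitem{Sha}
Y.~Shalom.
Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group.
\emph{Ann. of Math. (2)}, 152:113--182, 2000.

\bibitem{Shiu}
P.~Shiu.
A Brun--Titchmarsh theorem for multiplicative functions.
\emph{J. Reine Angew. Math.}, 313:161--170, 1980.

\bibitem{Ve}
A.~Venkatesh.
Sparse equidistribution problems, period bounds and subconvexity.
\emph{Ann. of Math. (2)}, 172:989--1094, 2010.

\bibitem{Wr}
T.~Wright.
Trilinear Kloosterman fractions I: partially fixed moduli and unbalanced convolutions.
Preprint, arXiv:2604.25177, 2026.

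\end{thebibliography}

\end{document}
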